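\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Liu's conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\UU}{\mathbb U}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\one}{\mathbf 1}
\newcommand{\AS}{\mathcal A}
\newcommand{\CS}{\mathcal C}
\newcommand{\DS}{\mathcal D}
\newcommand{\FS}{\mathcal F}
\newcommand{\HS}{\mathcal H}
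\newcommand{\LS}{\mathcal L}
\newcommand{\OS}{\mathcal O}
\newcommand{\TS}{\mathcal T}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\Xan}{X^{\an}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\RigDA}{RigDA}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\gr}{gr}

\title{Tropical Dolbeault cohomology, nearby motives and Liu's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the tropical Dolbeault cohomology of a smooth variety from its nearby
motive, and we identify Liu's monodromy operator with the motivic one. We apply this
to Liu's conjecture that monodromy induces Hodge symmetry when the residue field is
$\Fbar$. We prove that the conjecture implies Deligne's weight-monodromy conjecture
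for all smooth proper varieties over $p$-adic fields, as well as the
Kimura--O'Sullivan conjecture and the Lefschetz standard conjecture over $\Fbar$.
Granting the Tate conjecture, Liu's conjecture over $\C_p$ is equivalent to the
weight-monodromy conjecture together with Beilinson's conjecture on rational and
numerical equivalence. For large residue fields, we show that the cohomology is
finite dimensional exactly when the nearby motive is mixed Tate.
\end{abstract}

\maketitle

\section{Introduction}

Chambert-Loir and Ducros \cite{CLD} attached to every Berkovich space a bicomplex
$(\AS^{\bullet,\bullet},d',d'')$ of sheaves of real differential forms. For a variety
$X$ over a non-archimedean field $K$, its $d''$-cohomology $\HH^{i,j}(\Xan)$ is called
tropical Dolbeault cohomology. Liu \cite{Liu20} gave these groups a rational
structure, which Jell \cite{Jell} identified with tropical cohomology with rational
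coefficients. Liu \cite{Liu19} also found the \emph{monodromy operator}
\[
M\colon \HH^{i,j}(\Xan)\to \HH^{i-1,j+1}(\Xan),
\]
and Jell showed that up to sign it is the wave operator of Mikhalkin and Zharkov
\cite{MZ}. The central conjecture about these groups is the following
\cite[Conjecture 5.2]{Liu19}.

\begin{conj}
Let $K$ be complete, non-trivially valued and algebraically closed, with residue field
$\Fbar$. For every smooth proper variety $X$ over $K$ and all $i\ge j$, the map
$M^{i-j}\colon \HH^{i,j}(\Xan)\to\HH^{j,i}(\Xan)$ is an isomorphism.
\end{conj}

The evidence in \cite{Liu19,JellCurves} concerns curves and the bidegrees $(i,0)$. For
smooth projective tropical varieties with a rational triangulation, the analogous
statement is a theorem of Amini and Piquerez \cite{AP}. Liu points out the analogy
with Deligne's weight-monodromy conjecture. The latter is known in equal
characteristic \cite{Del,Ito}, but over $p$-adic fields only in special cases, such as
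complete intersections in toric varieties \cite{Sch}.

Our main result shows that Liu's conjecture contains Deligne's, along with several
conjectures on algebraic cycles in which no valued field appears.

\begin{thm}\label{thm main}
Assume that Liu's conjecture holds over one field $K$ with residue field $\Fbar$.
\begin{enumerate}
\item If $K$ has characteristic $0$, then the weight-monodromy conjecture holds for
every smooth proper variety over every finite extension of $\Q_p$, both in
$\ell$-adic cohomology for all $\ell\ne p$ and in Hyodo--Kato cohomology.
\item Every Chow motive over $\Fbar$ is finite dimensional in the sense of Kimura and
O'Sullivan.
\item If $K$ has characteristic $p$, then the Lefschetz standard conjecture holds for
the $\ell$-adic cohomology of every smooth projective variety over $\Fbar$.
\item The group $K_1(Y)$ is torsion for every smooth projective variety $Y$ over a
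finite field of characteristic $p$.
\end{enumerate}
\end{thm}

There is a converse. Recall three conjectures on smooth projective varieties $Y$ over
finite fields of characteristic $p$. \emph{Beilinson's conjecture} says that rational
and numerical equivalence agree with $\Q$-coefficients. \emph{Parshin's conjecture}
says that $K_n(Y)$ is torsion for $n>0$. \emph{Tate's conjecture} says that the order
of the pole of $\zeta(Y,s)$ at $s=i$ is the rank of the group of codimension $i$
cycles modulo numerical equivalence. We write $\C_p^\flat$ for the completed algebraic
closure of $\mathbb F_p(\!(\varpi)\!)$.

\begin{thm}\label{thm converse}
The conjectures of Beilinson and Parshin imply Liu's conjecture over $\C_p^\flat$.
Together with the weight-monodromy conjecture over $p$-adic fields, for one
$\ell\neq p$, they imply it over $\C_p$. If Tate's conjecture holds, then
\begin{align*}
\text{Liu over }\C_p^\flat&\iff\text{Beilinson},\\
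\text{Liu over }\C_p&\iff\text{Beilinson and weight-monodromy}.
\end{align*}
\end{thm}

We do not prove Liu's conjecture itself. Theorem \ref{thm main} says what any proof
has to achieve, and by Theorem \ref{thm converse} a counterexample over $\C_p$ or
$\C_p^\flat$ would refute one of the classical conjectures.

Both results rest on an unconditional description of tropical Dolbeault cohomology.
Let $K$ be algebraically closed with value group $\Q$ and arbitrary residue field $k$.
By \cite{AGV,BGV}, a smooth variety $X$ over $K$ has a \emph{nearby motive}
$\Psi h(X)$. This is a Voevodsky motive over $k$ with a monodromy operator $N$. Let
$\TT$ be the motive over $k$ given by Mikami's tropical Milnor $K$-groups \cite{Mik}.

\begin{thm}[Theorem \ref{thm comparison}]\label{thm intro comparison}
There are natural isomorphisms
\[
\HH^{i,j}(\Xan,\Q)\cong\Hom(\Psi h(X),\TT(i)[i+j]).
\]
For proper $X$ they identify $M$ with a non-zero multiple of $N$.
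\end{thm}

Jell asks when one tropicalization computes the cohomology of $\Xan$
\cite[Section 11]{Jell}. For proper $X$ this forces the cohomology to be finite
dimensional. For large residue fields we determine when that happens, extending his
result for curves \cite{JellCurves} to all dimensions.

\begin{thm}[Theorem \ref{thm finite}]
In the situation of Theorem \ref{thm intro comparison}, let $X$ be proper and let $k$
have infinite transcendence degree over its prime field. Then all $\HH^{i,j}(\Xan)$
are finite dimensional if and only if $\Psi h(X)$ is mixed Tate.
\end{thm}

The closest earlier work is Mikami's \cite{Mik}. Over trivially valued fields he proves
homotopy invariance and identifies tropical cohomology with the cohomology of tropical
$K$-sheaves. He deduces a Steenbrink type spectral sequence for semistable families
over a curve. Theorem \ref{thm intro comparison} adds mixed characteristic, arbitrary
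reduction and the comparison of monodromy operators. Its case $i=0$ is closely related
to Vezzani's Berkovich realization \cite{Vez}. Monodromy on the Chow groups of a
degenerate fiber was studied by Bloch, Gillet and Soul\'e \cite{BGS} and by Consani
\cite{Con}. The idea of reaching finite dimensionality of arbitrary motives through
degenerating hypersurfaces is Ayoub's \cite{Ay07}.

Two further arguments lead to Theorem \ref{thm main}. The first is a splitting lemma.
It shows that Liu's conjecture for varieties over $K$ extends to their products with
arbitrary Chow motives over $k$, including those that do not lift to $K$. The second
shows that injectivity of $M$ forces a cycle that vanishes in one fiber of a pencil to
be tropically trivial in the other smooth fibers.

The paper is arranged as follows. In Section \ref{sec symbols} we describe the sheaves
of closed $(i,0)$-forms by valuations and compute their cohomology on discs. In
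Section \ref{sec motive} we prove Theorem \ref{thm intro comparison}. Section
\ref{sec weights} translates Liu's conjecture into a statement on motives, and
Section \ref{sec conjectures} proves Theorems \ref{thm main} and \ref{thm converse}.
Section \ref{sec finite} treats finiteness and Section \ref{sec questions} collects
open questions.

\section*{Notations and conventions}

The field $K$ is always complete, non-trivially valued and algebraically closed. Its
valuation ring is $K^\circ$, its residue field is $k$, and $\Gamma=\log|K^*|$. If
$\Gamma=\Q$, we fix $\varpi\in K$ with $\log|\varpi|=-1$. We normalize $\C_p$ and
$\C_p^\flat$ so that $\Gamma=\Q$. We write $\BB=\{|z|\le1\}$ and $\UU=\{|z|=1\}$. Chow
groups, Milnor $K$-groups and motives have rational coefficients, and
$\tw i$ stands for $(i)[2i]$. Motives of varieties are homological and denoted $h(X)$.

\section{Tropical symbols}\label{sec symbols}

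In this section we introduce sheaves that recover tropical Dolbeault cohomology on
spaces without boundary, and whose stalks depend only on completed residue fields.

\subsection{Definitions}

\begin{defn}
Let $L$ be a complete extension of $K$. A \emph{refinement} of $L$ is a valuation $w$
of $L$, of any rank, with $K^\circ\subset\OS_w\subset L^\circ$. Put
\[
\Gamma_w=(L^*/K^*\OS_w^*)\otimes\Q,\qquad \widehat\Gamma_w=(L^*/\OS_w^*)\otimes\Q .
\]
We define $K_i^T(L)$ as the image of $K^M_i(L)\to\prod_w\Lambda^i\Gamma_w$, and
$\widehat K^T_i(L)$ as the image of $K^M_i(L)\to\prod_w\Lambda^i\widehat\Gamma_w$.
For a field $F\supset k$ we define $K^T_i(F)$ in the same way, using all valuations of
$F$ that are trivial on $k$.
\end{defn}

These maps exist because the values of $f$ and $1-f$ are linearly dependent. The
groups $K^T_i(F)$ are those of \cite{Mik}. Refinements extend to larger fields, so
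$K^T_i(L)\to K^T_i(L')$ is injective for every extension $L'/L$, and likewise for
$\widehat K^T_i$. If $L'/L$ is finite Galois with group $G$, then
$K^M_i(L)=K_i^M(L')^G$. Hence
\begin{equation}\label{eq galois}
K_i^T(L)=K^T_i(L')^G .
\end{equation}

Given units $f=(f_1,\dots,f_n)$ on an analytic space and $\alpha\in\Lambda^i\Q^n$, we
obtain a linear combination of symbols $\alpha(f)$ and a form $\alpha(d'\log|f|)$.

\begin{lem}\label{lem vanishing}
Let $x$ be a point of a strictly $K$-analytic space without boundary. The following
are equivalent.
\begin{enumerate}
\item The element $\alpha(f)$ vanishes in $K^T_i(\HS(x))$.
\item Some strictly affinoid neighborhood of $x$ is a finite union of strictly affinoid
domains $V$, for each of which $\alpha$ lies in the ideal generated by the
$m\in\Z^n$ such that $|f^m|$ is constant on $V$.
\item The form $\alpha(d'\log|f|)$ vanishes near $x$.
\end{enumerate}
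The first two conditions remain equivalent for $\widehat K^T_i$ if ``constant'' is
replaced by ``equal to $1$''.
\end{lem}

\begin{proof}
Let $V_0$ be a strictly affinoid neighborhood of $x$. As $x$ is an inner point of
$V_0$, the fiber over $x$ of the adic space $V_0^{\mathrm{ad}}$ consists of all
refinements of $\HS(x)$ \cite[Section 2.5]{Ber}. A finite cover by strictly affinoid
domains also covers the adic space. So (2) implies (1).

Assume (1) and let $w$ be a refinement of $\HS(x)$. Then $\alpha$ lies in the ideal
generated by the kernel of $\Z^n\to\Gamma_w$. For $m$ in a basis of this kernel choose
$c_m\in K^*$ with $f^m/c_m\in\OS_w^*$. The equations $|f^m|=|c_m|$ define a rational
domain as in (2) whose adic space contains $w$. The map $V_0^{\mathrm{ad}}\to V_0$ goes
from a quasi-compact space to a Hausdorff space, so it is closed. Hence these domains
cover the preimage of a neighborhood of $x$, and (2) follows by quasi-compactness. For
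$\widehat K^T_i$ take $c_m=1$.

Finally, $\log|f|(V_0)$ is a finite union of integral $\Gamma$-affine polytopes, and the
form vanishes on $V_0$ if and only if $\alpha$ vanishes on the linear space of each of
them \cite[Lemme 3.2.2]{CLD}. Thus (2) and (3) are equivalent.
\end{proof}

\begin{defn}
Let $X$ be a good analytic space over a complete extension of $K$. We let $\TS^i$ be the
quotient of $\Lambda^i(\OS_X^*\otimes\Q)$ by the sections that vanish in
$K^T_i(\HS(x))$ at every point $x$. We define $\widehat\TS^i$ in the same way from
$\widehat K^T_i$. Both sheaves are zero for $i<0$.
\end{defn}

By injectivity, the locus where $\alpha(f)$ vanishes is the preimage of the
corresponding locus in $\Gm^{n,\an}$. It is therefore open by Lemma
\ref{lem vanishing}. Moreover $\OS_{X,x}$ has dense image in $\HS(x)$, and elements
close to $1$ are units for all refinements. It follows that
\begin{equation}\label{eq stalks}
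\TS^i_x=K^T_i(\HS(x)),\qquad \widehat\TS^i_x=\widehat K^T_i(\HS(x)).
\end{equation}
If $X$ is a variety over $K$, then by Lemma \ref{lem vanishing} the sheaf $\TS^i$ on
$\Xan$ is Liu's rational subsheaf of $\AS^{i,0}$. So $\AS^{i,\bullet}$ is a fine
resolution of $\TS^i\otimes\R$ \cite[Section 3]{Liu19}. We put
$\HH^{i,j}(\Xan,\Q)=\HH^j(\Xan,\TS^i)$. For proper $X$ we have
$\HH^{i,j}(\Xan)=\HH^{i,j}(\Xan,\Q)\otimes\R$.

\subsection{Discs and monodromy}

\begin{prop}\label{prop disc}
For every affinoid space $X$, pullback and multiplication by $\{z\}$ give isomorphisms
\[
R\Gamma(X\times\BB,\TS^i)\cong R\Gamma(X,\TS^i),\qquad
R\Gamma(X\times\UU,\TS^i)\cong R\Gamma(X,\TS^i\oplus\TS^{i-1}).
\]
\end{prop}

\begin{proof}
By proper base change for compact spaces and \eqref{eq stalks}, it suffices to treat
$D=\BB_L$ and $D=\UU_L$ for a complete extension $L$ of $K$. By \eqref{eq galois} and
passage to the limit over finite Galois extensions, we may assume that $L$ is
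algebraically closed. Let $\OS^1$ be the sheaf of functions with $|f-1|<1$, and put
$\FS=(\OS_D^*/L^*\OS^1)\otimes\Q$. We claim that multiplication is an isomorphism
\begin{equation}\label{eq residue}
K^T_{i-1}(L)\otimes\FS\to\TS^i/K^T_i(L).
\end{equation}

The stalks of $\TS^i$ are spanned by symbols whose entries are constants or functions
$z-a$. The Steinberg relation for $\frac{z-a}{b-a}+\frac{z-b}{a-b}=1$ shows that symbols
with at most one non-constant entry suffice. So \eqref{eq residue} is surjective.

We check injectivity at a point $y$. If $y$ has type $1$ or $4$, then $\FS_y=0$. If $y$
has type $2$, it is the Gauss point for some coordinate $u$. A basis of $\FS_y$ is
given by the $u-a$, where $a$ runs through representatives of the residue field of
$L$. Let $w$ be a refinement of $L$. Composing the valuation of $y$ with the order at
the reduction of $a$ and then with $w$, we get a refinement $w_a$ of $\HS(y)$. We have
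$\Gamma_{w_a}=\Gamma_w\oplus\Q\cdot(u-a)$, and the other basis vectors map into
$\Gamma_w$. So if $\sum_a\beta_a\{u-a\}$ lies in $K^T_i(L)$, then each $\beta_a$
vanishes in $\Lambda^{i-1}\Gamma_w$ for all $w$, which means $\beta_a=0$. If $y$ has
type $3$, then $\FS_y$ is spanned by one function $z-a$, and $w$ extends to $\HS(y)$
with group $\Gamma_w\oplus\Q\cdot(z-a)$. The same argument applies.

Since $D$ is compact and contractible, it remains to compute the cohomology of $\FS$.
The space $D$ has cohomological dimension one, so $\HH^1(D,\FS)$ is a quotient of
$\mathrm{Pic}(D)\otimes\Q=0$. A global section of $\FS$ is locally given by a rational
function $f$, and it is determined by the slopes of $\log|f|$ in all directions of
$\PP^{1,\an}_L$ at the points of $D$. These slopes form a balanced flow on a finite
subtree of $D$, together with the directions that leave $D$. All such directions start
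at the Gauss point; there is one for $\BB$ and there are two for $\UU$. Removing leaves
one at a time shows that the flow vanishes on the tree. So $\HH^0(\BB_L,\FS)=0$ and
$\HH^0(\UU_L,\FS)=\Q\cdot z$.
\end{proof}

\begin{lem}\label{lem extension}
Let $\Gamma=\Q$. Left multiplication by $\{\varpi\}$ gives exact sequences
\[
0\to\TS^{i-1}\to\widehat\TS^i\to\TS^i\to0 .
\]
For a proper variety $X$, the operator $M$ is up to sign the real linear extension of
the connecting map $\HH^{i,j}(\Xan,\Q)\to\HH^{i-1,j+1}(\Xan,\Q)$.
\end{lem}

\begin{proof}
For each refinement $w$ of $L=\HS(x)$, the sequence
$0\to\Lambda^{i-1}\Gamma_w\to\Lambda^i\widehat\Gamma_w\to\Lambda^i\Gamma_w\to0$ is exact.
So only exactness in the middle needs proof. Compose $-\log|\cdot|$ with a
$\Q$-linear retraction $\R\to\Q$. This gives $\lambda\colon L^*\to\Q$ that factors
through every $\widehat\Gamma_w$ and has $\lambda(\varpi)=1$. Let
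$\alpha\in\Lambda^i(L^*\otimes\Q)$ vanish in $K^T_i(L)$, and let $\beta$ be its
contraction with $\lambda$. Then $\alpha=\varpi\wedge\beta$ in every
$\Lambda^i\widehat\Gamma_w$, as required.

On $\Xan$ define $c\colon\widehat\TS^i\to\AS^{i-1,0}$ by
\[
c\{f_1,\dots,f_i\}=\sum_{m}(-1)^{m-1}\log|f_m|\bigwedge_{l\ne m}d'\log|f_l| .
\]
This is well defined by the last part of Lemma \ref{lem vanishing}. We have
$c(\{\varpi\}\beta)=-\beta$. The definition
$M(d'x_1\wedge\dots\wedge d'x_i)=\sum_m(-1)^{i-m}\bigwedge_{l\neq m}d'x_l\wedge d''x_m$
gives $d''c(\alpha)=M\alpha$. So in the derived category the restriction of
$M\colon\AS^{i,\bullet}\to\AS^{i-1,\bullet}[1]$ to $\TS^i$ is up to sign the connecting
morphism.
\end{proof}

\section{Comparison with the nearby motive}\label{sec motive}

\subsection{Algebraic and analytic motives}\label{sec recall}

We write $\DA$ and $\RigDA$ for the stable $\infty$-categories of algebraic and rigid
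analytic \'etale motives \cite{Ay15,AGV}. An object of $\RigDA(K)$ is a sequence
$(E^i)_{i\ge0}$ of $\BB$-invariant \'etale hypersheaves of complexes on smooth
affinoids, together with identifications of $E^{i-1}$ with the reduced part of
$E^i(-\times\UU)$. For a variety $X$ over $K$ we also write $h(X)$ for the compact
object $h(\Xan)$. We use the following results.

\begin{enumerate}
\item[(R1)] There is a monoidal functor $\xi\colon\DA(k)\to\RigDA(K)$ with
$\xi h(\mathfrak Y_k)=h(\mathfrak Y^{\rig})$ for smooth formal $K^\circ$-schemes
$\mathfrak Y$. It has a right adjoint $\chi$. For a noetherian subring $O\subset K^\circ$,
the inclusion of the formal generic fiber of a smooth $O$-scheme in its analytic
generic fiber induces a monoidal transformation $\xi(E_k)\to E_K^{\an}$ for
$E\in\DA(O)$ \cite[Section 3.1]{AGV}.

\item[(R2)] Let $\Gamma=\Q$. Then $\chi$ identifies $\RigDA(K)$ with modules over
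$\chi\one=\one\oplus\one(-1)[-1]$. Extension of scalars along the augmentation
$\varepsilon$ is the nearby motive functor $\Psi$. It refines to a monoidal equivalence
of $\RigDA(K)$ with pairs $(C,N)$, where $C\in\DA(k)$ and $N\colon C\to C(-1)$ is
ind-nilpotent. Here $\xi C$ corresponds to $(C,0)$, and the right adjoint
$\varepsilon_*$ of $\Psi$ sends $E$ to the cofree pair $\bigoplus_{n\ge0}E(-n)$
\cite[Theorems 1.3 and 2.1]{BGV}.

\item[(R3)] Let $K$ be $\C_p$ or $\C_p^\flat$, and let $X$ be smooth, proper and defined
over a local subfield $F$. After a finite extension of $F$, the pair $\Psi h(X)$
descends to the residue field of $F$. The $\ell$-adic realization of its dual is
$\HH^*(X,\Q_\ell)$, with a Frobenius lift and, up to a non-zero scalar, the monodromy
operator. For $K=\C_p$ the rigid realization gives Hyodo--Kato cohomology in the same
way. See \cite[Section 1.5]{BGV} and \cite[Section 11]{Ay14}.

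\item[(R4)] A compact motive over a rigid space becomes constant on a neighborhood of any
$K$-point. See \cite[Theorem 2.8.15]{AGV} and \cite[Section 2.5]{BV}.

\item[(R5)] Over an algebraically closed field, the motive of a variety of dimension
less than $d$ lies in the thick subcategory generated by twists of motives of smooth
projective varieties of dimension less than $d$. This follows from \cite{dJ}. An
alteration $X'\to X$ of smooth varieties induces a split surjection $h(X')\to h(X)$.
\end{enumerate}

We record three consequences. First, let $a$ be a unit with $|a|\le1$ on a smooth
affinoid $V$. The disc bundle $\{|z|\ge|a|\}\subset V\times\PP^1$ is covered by the
annulus bundle $\{|a|\le|z|\le1\}$ and the disc bundle $\{|z|\ge1\}$. By
Mayer--Vietoris,
\begin{equation}\label{eq annulus}
h(V\times\UU)\cong h(\{|a|\le|z|\le1\}).
\end{equation}
In the same way $h(\UU)\cong h(\BB\smallsetminus0)\cong h(\Gm)$.

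Second, let $W$ be smooth and proper over a neighborhood of $0$ in $\PP^1_K$. After
rescaling the coordinate, its relative motive is constant over $\BB$ by (R4). By
homotopy invariance, the map $W_\BB\to\BB\times W_\BB$ is then an isomorphism of motives
over $\BB$. Hence for every smooth space $E$ with a map to $\BB$, the natural maps give
\begin{equation}\label{eq constant}
h(E\times_\BB W_\BB)\cong h(E)\otimes h(W_\BB)\cong h(E)\otimes h(W_0).
\end{equation}

Third, let $K$ be $\C_p$ or $\C_p^\flat$. A smooth proper variety over $K$ is a fiber of a
smooth proper family over a smooth base defined over a local field. Algebraic points
are dense in the $K$-points of the base. By (R4), we may replace the variety by one
defined over a local field without changing its motive in $\RigDA(K)$, its dimension,
or its projectivity.

\subsection{The tropical motive}

\begin{prop}\label{prop represent}
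There is an object $\TS_K\in\RigDA(K)$ such that
\[
\Hom(h(X),\TS_K(i)[i+j])=\HH^j(X,\TS^i)
\]
for smooth affinoids and for analytifications of smooth varieties.
\end{prop}

\begin{proof}
Put $E^i(X)=R\Gamma(X,\TS^i)$. Let $U\to X$ be an \'etale surjection of affinoids, in
the rigid sense. Descent can be checked on stalks of the Berkovich space $X$. The
fiber of $U$ over $x$ is the spectrum of a finite \'etale $\HS(x)$-algebra $B$. By proper
base change and \eqref{eq stalks}, the stalk of the \v Cech complex is
$K^T_i(B^{\otimes(\bullet+1)})$. It resolves $K^T_i(\HS(x))$, by \eqref{eq galois} and
the vanishing of Galois cohomology with rational coefficients. So $E^i$ is an \'etale
sheaf, and being bounded below it is a hypersheaf. Proposition \ref{prop disc} gives
the remaining structure. For a variety use a locally finite affinoid cover.
\end{proof}

The section $1$ of $\TS^0$ defines a unit map $\one\to\TS_K$. Through it, every class in
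motivic cohomology $\HH^{i+j}(X,\Q(i))$ has a \emph{tropical class} in
$\HH^{i,j}(\Xan,\Q)$. We put $\TT=\chi\TS_K$.

The heart of the homotopy $t$-structure on $\DA(k)$ is the category of rational cycle
modules \cite{Deg,Ros}. It is monoidal with unit $K^M_*$, and the twist $(1)[1]$ is
$t$-exact.

\begin{prop}\label{prop heart}
The object $\TT$ lies in the heart. Its value on a function field $F$ over $k$ is
$K^T_*(F)$, and the unit map induces the surjection $K^M_*(F)\to K^T_*(F)$.
\end{prop}

\begin{proof}
Let $Y$ be smooth and affine with function field $F$, and choose a smooth formal lift.
The generic fibers of the dense affine opens of $Y$ are compact. Their intersection is
one point $x$, and $\HS(x)$ has residue field $F$ and value group $\Gamma$. So the
colimit of $\Hom(h(Y'),\TT(i)[i+j])$ over these opens $Y'$ is zero for $j\neq0$. For
$j=0$ it is $K^T_i(\HS(x))=K^T_i(F)$. The last assertion holds because the structure
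maps of $\TS_K$ are given by multiplication with $\{z\}$.
\end{proof}

As a quotient of the unit of the heart, $\TT$ is a commutative algebra in the heart and
hence in $\DA(k)$. For smooth $Y$ over $k$ put
$\HH^{i,j}(Y)=\Hom(h(Y),\TT(i)[i+j])$.

\begin{cor}\label{cor chow}
We have $\HH^{i,j}(Y)=0$ for $j>i$, and the unit map induces
$\CH^i(Y)\cong\HH^{i,i}(Y)$. If $k=\Fbar$, it also induces
$\CH^i(Y,1)\cong\HH^{i,i-1}(Y)$.
\end{cor}

\begin{proof}
The groups $\HH^{i,j}(Y)$ are the cohomology of the Gersten complex with terms
$\bigoplus_{y\in Y^{(j)}}K^T_{i-j}(k(y))$. It is a quotient of the Gersten complex of
$K^M_*$, whose last two cohomology groups are $\CH^i(Y,1)$ and $\CH^i(Y)$. Now
$K^T_0(F)=\Q$ and $K^T_1(F)=(F^*/k^*)\otimes\Q$, and $\Fbar^*$ is torsion.
\end{proof}

\begin{thm}\label{thm comparison}
Let $\Gamma=\Q$. Then $\TS_K\cong\varepsilon_*\TT$. Hence for every smooth variety $X$,
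\[
\HH^{i,j}(\Xan,\Q)\cong\Hom_{\DA(k)}(\Psi h(X),\TT(i)[i+j]).
\]
If $X$ is proper, then $M$ corresponds to composition with $N$, up to a non-zero
constant that depends only on $(i,j)$.
\end{thm}

\begin{proof}
By (R2), the object $\TS_K$ is given by a $\chi\one$-module structure on $\TT$. The
algebra $\chi\one$ is connective and $\TT$ lies in the heart. So this structure is
determined by the action map $\TT(-1)[-1]\to\TT$ in the heart. Since $\TT$ is a quotient
of $K_*^M$, that map is determined by an element of $K^T_1(k)=0$. Thus the action
factors through $\varepsilon$, which proves the first two claims.

The sequences of Lemma \ref{lem extension} commute with pullback and with right
multiplication by $\{z\}$. So the $\widehat\TS^i$ define an object $\widehat\TS_K$ and a
triangle
\begin{equation}\label{eq triangle}
\TS_K(-1)[-1]\to\widehat\TS_K\to\TS_K\xrightarrow{\ \mu\ }\TS_K(-1),
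\end{equation}
where $\mu$ induces $\pm M$. By (R2), the map $\mu$ is given by its components
\[
(\mu_n)\in\Hom(\Psi\varepsilon_*\TT,\TT(-1))=\prod_{n\ge0}\Hom(\TT,\TT(n-1)).
\]
For $n\ge2$ we have $\mu_n=0$, since $\TT(n-1)$ is a negative shift of an object of the
heart. Further $\mu_1\in\Hom(\TT,\TT)=\Q$, and $\mu_0=\chi\mu$.

We show $\chi\mu=0$. The object $\chi\widehat\TS_K$ lies in the heart. With $F$ and $x$ as
in the proof of Proposition \ref{prop heart}, its value on $F$ is
$\widehat K^T_*(\HS(x))$. For every refinement $w$ of $\HS(x)$ we have
$\widehat\Gamma_w=\Gamma\oplus\Gamma_w$, and elements of absolute value one map to the
second summand. So the unit map $K^M_*(F)\to\widehat K^T_*(\HS(x))$ factors through
$K^T_*(F)$. This gives a section of $\chi\widehat\TS_K\to\TT$, whence $\chi\mu=0$.

Thus $\mu$ acts as composition with $\mu_1N$. Finally $\mu_1\ne0$, because on a Tate curve
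$M$ maps $d'\log|z|$ to the non-zero class of $d''\log|z|$.
\end{proof}

\begin{rem}\label{rem base change}
Let $k=\Fbar$ and let $\Gamma$ be arbitrary. Then $K$ contains a field $K_0$ equal to
$\C_p$ or $\C_p^\flat$. Pullback of symbols maps $\TS_{K_0}$ to the direct image of
$\TS_K$. This map becomes an isomorphism under $\chi$ by Proposition \ref{prop heart},
so it is an isomorphism by (R2). Hence base change from $K_0$ to $K$ preserves the
cohomology of smooth proper varieties, and it commutes with $M$. Liu's conjecture over
$K$ therefore implies Liu's conjecture over $K_0$.
\end{rem}

\section{Weights and monodromy}\label{sec weights}

In this section $K$ is $\C_p$ or $\C_p^\flat$.

\subsection{Weight complexes}

Let $\DS$ be the homotopy category of compact $\TT$-modules in $\DA(k)$. By Corollary
\ref{cor chow} and duality, $-\otimes\TT$ embeds the category $\Chow(k)$ of Chow motives
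fully faithfully in $\DS$, and $\Hom_\DS(A,B[r])=0$ for Chow motives $A,B$ and $r>0$.
Chow motives generate $\DS$. So they form the heart of a bounded weight structure
\cite{Bon}, and there is an exact monoidal weight complex functor
\[
t\colon\DS\to K^b(\Chow(k)).
\]
It is the identity on $\Chow(k)$ and is compatible with the weight complex functor for
compact objects of $\DA(k)$ \cite{Sos,Aok}.

We say that $C$ \emph{lies in degrees} $[a,b]$ if it has a filtration with graded pieces
$A^r[-r]$, $a\le r\le b$, where the $A^r$ are Chow motives, $A^b[-b]$ is the subobject
and $A^a[-a]$ is the quotient. Then $t(C)$ is a complex $(A^\bullet,\partial)$. The upper
and lower bounds can be checked separately, pass to retracts, and are detected by $t$.
There are no non-zero maps from an object in degrees $>r$ to one in degrees $\le r$.

A \emph{pair} is an object $C$ of $\DS$ with a map $N\colon C\to C(-1)$. Morphisms of pairs
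are morphisms in $\DS$ that commute with $N$, and tensor products are formed by the
Leibniz rule. A Chow motive is a pair with $N=0$. For a compact $E\in\RigDA(K)$ we get a
pair $R(E)=\Psi E\otimes\TT$, and we write $R(X)=R(h(X))$.

\begin{defn}
For $a\ge0$ let $S_a=\bigoplus_{j=0}^a\one(j)[a]$, where $N$ maps each summand identically
to the twist of the next and kills the last one. A pair is \emph{pure} if it is
isomorphic to a finite sum $\bigoplus_aP_a\otimes S_a$ with Chow motives $P_a$. A pair
$C$ has \emph{property} (L) if
\[
N^r\colon\Hom(\one,C\tw i[-r])\to\Hom(\one,C\tw{i-r}[r])
\]
is bijective for all $i\in\Z$ and $r\ge0$.
\end{defn}

The summands of $S_a$ lie in degrees $-a,-a+2,\dots,a$. By Theorem
\ref{thm comparison}, Liu's conjecture for $X$ is property (L) for $R(X)^\vee$.

\begin{thm}\label{thm pure}
The following are equivalent.
\begin{enumerate}
\item Liu's conjecture holds over $K$.
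\item The pair $R(X)$ is pure for every smooth proper variety $X$ over $K$, and
$\HH^{i,j}(Y)=0$ for every smooth projective variety $Y$ over $k$ and all $i\ne j$.
\end{enumerate}
\end{thm}

We prove this after two lemmas.

\subsection{Motives modulo lower dimension}

Let $\CS\subset\Chow(k)$ be a full subcategory closed under sums, retracts and the twists
$\tw i$. Let $\Chow(k)/\CS$ be the quotient by the morphisms that factor through $\CS$,
and let $\bar t\colon\DS\to K^b(\Chow(k)/\CS)$ be induced by $t$. A Chow motive lies in
$\CS$ if and only if $\bar t$ kills it.

\begin{lem}\label{lem low}
Let $d\ge1$ and assume that $\CS$ contains the motives of all smooth projective
varieties of dimension less than $d$.
\begin{enumerate}
\item If $X$ is smooth projective of dimension $d$ over $K$, then $\bar tR(X)$ is a retract
of a complex concentrated in degree $0$.
\item If $Y$ is smooth projective of dimension $d$ over $k$, then $\bar th(Y)$ is a retract
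of $\bar tR(X)$ for a smooth hypersurface $X\subset\PP^{d+1}_K$ of degree prime to $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U$ be dense and open in a smooth projective $Y$ of dimension $d$. By (R5) and
duality, $\bar t$ inverts both of the maps
\begin{equation}\label{eq open}
h(U)\to h(Y)\cong h(Y)^\vee\tw d\to h(U)^\vee\tw d .
\end{equation}

(1) We may assume that $X$ is defined over a local field. By \cite{dJ} and (R5) we may
further assume that it has a projective strictly semistable model. Let $\mathfrak X$ be
the resulting formal $K^\circ$-scheme, and $\mathfrak X_r$ the open part where at most
$r+1$ components of the special fiber meet. As $\mathfrak X_0$ is smooth,
\eqref{eq open} shows that $\bar tR(\mathfrak X_0^{\rig})$ is the sum of the motives of
the components. So it suffices to show that $\bar tR$ kills the cone $Q$ of
$h(\mathfrak X_{r-1}^{\rig})\to h(\mathfrak X_r^{\rig})$ for $r\ge1$.

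Let $Z$ be the complement of $\mathfrak X_{r-1}$ in $\mathfrak X_r$. It is smooth of
dimension $d-r$ over $k$. By Mayer--Vietoris we may replace $\mathfrak X_r$ by an open
subset that is \'etale over $\mathfrak S\times\widehat{\mathbb A}^{d-r}$, where
$\mathfrak S=\operatorname{Spf}K^\circ\langle z_0,\dots,z_r\rangle/(z_0\cdots z_r-\pi)$
and $0<|\pi|<1$. Then $Z$ is \'etale over $\mathbb A^{d-r}_k$; let $\mathfrak Z$ be its
\'etale lift. Form the fiber product of $\mathfrak X_r$ and
$\mathfrak S\times\mathfrak Z$ over $\mathfrak S\times\widehat{\mathbb A}^{d-r}$, and remove
the complement of the diagonal in $Z\times_{\mathbb A^{d-r}}Z$. The result is a common
Nisnevich neighborhood of $Z$ in both. By excision $Q\cong Q_0\otimes\xi h(Z)$, where
$Q_0$ is the analogous cone for the origin in $\mathfrak S$.

The motive $Q_0$ is built by cones from the motives of the subsets
$\{|z_m|=1,\ m\in I\}$ of $\mathfrak S^{\rig}$, for $I\subsetneq\{0,\dots,r\}$. These are
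iterated annulus bundles, so $Q_0$ is mixed Tate by \eqref{eq annulus}. Since
$\dim Z<d$, we get $\bar tR(Q)=0$.

(2) The variety $Y$ is birational to a hypersurface in $\PP^{d+1}_k$. Add hyperplanes to
make the degree prime to $p$. Lift the equation to the ring of integers $O$ of a local
field, in such a way that the generic fiber is smooth; call its base change to $K$
$X$. Removing a closed subset of the special fiber gives a smooth $O$-scheme
$\mathcal U$ whose geometric special fiber is a dense open $U\subset Y$. The class of
the diagonal is a pairing $h(\mathcal U)\otimes h(\mathcal U)\to\one\tw d$. By (R1), the
Poincar\'e pairing of $X$ therefore restricts along $\xi h(U)\to h(X)$ to the class of
the diagonal of $U$. Hence the composite
\[
h(U)\to R(X)\cong R(X)^\vee\tw d\to h(U)^\vee\tw d
\]
equals \eqref{eq open}, and $\bar t$ inverts it.
\end{proof}

\subsection{The splitting lemma}

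Let $\LS$ be the class of pairs that are retracts of finite sums of pairs $R(X)\tw i$,
with $X$ smooth projective. It is closed under tensor products and duals, and by
\cite{dJ} and (R5) it contains $R(X)$ for all smooth proper $X$. Liu's conjecture says
that all pairs in $\LS$ have property (L). In this subsection $\CS$ is the category of
Chow motives that belong to $\LS$.

\begin{lem}\label{lem split}
Assume Liu's conjecture over $K$. Let $C\in\LS$ be such that $\bar tC$ is a retract of a
complex concentrated in degree $0$. Then $C\cong\bigoplus_aP_a\otimes S_a$ with all
$P_a\in\CS$.
\end{lem}

\begin{proof}
Let $C$ lie in degrees $[-a,a]$. Then $C(-a-1)$ lies in degrees $\le-a-2$, so
$N^{a+1}=0$. If $a=0$, then $C$ is a Chow motive with $N=0$ and we are done. We let $a>0$
and use induction.

Write $tC=(A^\bullet,\partial)$, $A=A^a$ and $B=A^{-a}$. The filtration gives maps
\[
u\colon A[-a]\to C,\qquad v\colon C\to B[a]
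\]
with $u\partial=0$ and $\partial v=0$. We suppress twists and shifts of morphisms. By
hypothesis $\bar t(u)=0$. So $1_A=\partial\eta_0+w'w$, where $w\colon A\to A'$ and
$w'\colon A'\to A$ with $A'\in\CS$. Hence $u=uw'w$. The pair $A'^\vee\otimes C$ belongs to
$\LS$, and its property (L) shows that $uw'$ factors through $N^a$. The dual argument
applies to $v$. We obtain
\[
u=N^af,\quad f\colon A[-a]\to C(a),\qquad v=f'N^a,\quad f'\colon C(-a)\to B[a],
\]
where $f$ factors through $A'[-a]$.

On weight complexes, $f$ and $f'$ are given by maps $\phi,\phi'\colon A\to B\tw a$ with
$\partial\phi=0$ and $\phi'\partial=0$. The map $N^a$ is represented by some
$n\colon B\tw a\to A$. The two factorizations give $n\phi=1-\partial\eta$ and
$\phi'n=1-\eta'\partial$ for some $\eta,\eta'$. Thus $\phi'=\phi'n\phi=\phi$, and
\begin{equation}\label{eq phi}
\partial\phi=0,\qquad\phi\partial=0,\qquad n\phi=1-\partial\eta,\qquad
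\phi n=1-\eta'\partial .
\end{equation}
In particular $e=n\phi$ is idempotent and $\phi e=\phi$. The image $P$ of $e$ is a retract
of $A'$, so $P\in\CS$.

The pair $S=P\tw{-a}\otimes S_a$ has summands $P(j-a)[-a]$ for $0\le j\le a$. Define
$\alpha\colon S\to C$ and $\beta\colon C\to S$ by the components
\[
\alpha_j=N^jf|_P,\qquad\beta_j=enf'N^{a-j}.
\]
They commute with $N$, since $N^{a+1}=0$. For the same reason $\beta_j\alpha_l=0$ if $l>j$.
The map $\beta_j\alpha_j$ is an endomorphism of a shifted Chow motive, so we can compute
it on weight complexes. It equals $en\phi n\phi|_P=1_P$. Hence $\beta\alpha$ is triangular
and invertible, and $C\cong S\oplus C'$ as pairs, with $C'=\ker\beta$.

By \eqref{eq phi} we have $u=ue=\alpha_ae$ and $v=\phi nv=\phi\beta_0$. So the projection to
$C'$ kills $u$, and $v$ kills $C'$. It follows that $C'$ is a retract of the cone of $u$
and also of the fiber of $v$. Thus it lies in degrees $[-a+1,a-1]$. As a retract of $C$ it
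satisfies the hypotheses, and the induction applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm pure}]
Assume (1). We show by induction on $d$ that $\CS$ contains $h(Y)$ for all smooth
projective $Y$ of dimension $d$. For $d=0$ this is clear. For $d\ge1$ choose $X$ as in
Lemma \ref{lem low}(2). By Lemma \ref{lem low}(1) and Lemma \ref{lem split} we have
$\bar tR(X)=0$. Hence $\bar th(Y)=0$, that is, $h(Y)\in\CS$.

So $\CS=\Chow(k)$. Now Lemma \ref{lem split} applies to every pair in $\LS$ and shows
that it is pure. Property (L) for $h(Y)^\vee$, where $N=0$, gives $\HH^{i,j}(Y)=0$ for
$i\neq j$.

Conversely, assume (2). Then $\Hom(\one,P[r])=0$ for every Chow motive $P$ and $r\ne0$.
So each $P\otimes S_a$ has property (L), and hence so does
$R(X)^\vee\cong R(X)\tw{-\dim X}$.
\end{proof}

\section{Relation with the classical conjectures}\label{sec conjectures}

In this section we prove Theorems \ref{thm main} and \ref{thm converse}. By Remark
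\ref{rem base change} we may take $K$ to be $\C_p$ or $\C_p^\flat$. In the first three
subsections we assume Liu's conjecture over $K$.

\subsection{Weight-monodromy and \texorpdfstring{$K_1$}{K1}}

Let $X$ be as in (R3). Write $\HH^*$ for one of the cohomology theories considered there,
and also for the corresponding realization of Chow motives over $k$. Let
$tR(X)^\vee=A^\bullet$. The weight spectral sequence
$E_1^{r,w}=\HH^w(A^r)\Rightarrow\HH^{w+r}(X)$ is functorial from $E_2$ on \cite{Bon}. Its
row $w$ is pure of weight $w$ \cite{Del,KM}, so it degenerates at $E_2$. Hence the
Frobenius weight filtration $W$ satisfies
\begin{equation}\label{eq graded}
\gr^W_w\HH^{w+r}(X)=\HH^r(\HH^w(A^\bullet)),
\end{equation}
and on these groups monodromy is induced by a non-zero multiple of $t(N)$.

\begin{proof}[Proof of Theorem \ref{thm main}(1) and (4)]
By Theorem \ref{thm pure} we have $R(X)^\vee\cong\bigoplus_aP_a\otimes S_a$. So
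\eqref{eq graded} gives
\[
\gr^W\HH^m(X)=\bigoplus_a\bigoplus_{j=0}^a\HH^{m+a}(P_a)(j).
\]
The summand $(a,j)$ has weight $m+a-2j$, and $N$ maps it isomorphically to the summand
$(a,j+1)$ for $j<a$. Hence $N^r\colon\gr^W_{m+r}\HH^m(X)\to\gr^W_{m-r}\HH^m(X)(-r)$ is
bijective for all $r\ge0$. This is the weight-monodromy conjecture.

For smooth projective $Y$ over $\Fbar$, Theorem \ref{thm pure} and Corollary
\ref{cor chow} give $K_1(Y)\otimes\Q=\bigoplus_i\CH^i(Y,1)=0$. The case of finite fields
follows by transfer.
\end{proof}

\subsection{Finite dimensionality of motives}

\begin{prop}\label{prop deform}
Let $B\subset\PP^1_K$ be an open subset containing $0$ and $\infty$, and let $W\to B$ be
smooth and projective with connected fibers. Let $\alpha\in\CH^i(W)$ restrict to zero in
$\CH^i(W_\infty)$. Then the tropical class of $\alpha|_{W_0}$ is zero.
\end{prop}

\begin{proof}
The unit map $\one\to\TS_K$ lifts to $\widehat\TS_K$. By \eqref{eq triangle}, the operator $M$
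therefore kills tropical classes of motivic cohomology classes. For smooth projective
$V$, it is injective on $\HH^{i+1,i}(V^{\an})$ by Liu's conjecture. So every element of
$\HH^{2i+1}(V,\Q(i+1))$ has tropical class zero.

Rescale the coordinate so that \eqref{eq constant} holds. Let $W'\to B'$ and $\alpha'$ be
the pullbacks of $W\to B$ and $\alpha$ along $z\mapsto z+1/z$. The fibers of $W'$ over $z=0$
and $z=\infty$ are copies of $W_\infty$. On their complement we have the class
$\alpha'\cup\{z\}$, with residues $\pm\alpha|_{W_\infty}=0$. So it extends to a class
$\gamma\in\HH^{2i+1}(W',\Q(i+1))$.

By \cite{dJ} there is a smooth projective $V$ with a map $z\colon V\to\PP^1$ such that
$V'=z^{-1}(B')$ is an alteration of $W'$. Extend the pullback of $\alpha'$ to
$\alpha_V\in\CH^i(V)$. The pullback of $\gamma$ to $V'$ and the class $\alpha_V\cup\{z\}$ on
$z^{-1}(\Gm)$ agree on the intersection. By Mayer--Vietoris they come from a class on $V$,
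whose tropical class is zero. By (R5), the tropical class of $\gamma$ is zero as well.

The map $z\mapsto z+1/z$ sends $\UU$ into $\BB$. By \eqref{eq constant}, the part of
$W'^{\an}$ over $\UU$ has motive $h(W_0)\oplus h(W_0)(1)[1]$. The restriction of $\gamma$ to
the second summand is $\pm\alpha|_{W_0}$. The claim follows.
\end{proof}

An object of a rigid pseudo-abelian $\Q$-linear tensor category is \emph{finite
dimensional} if it is the sum of an object with a vanishing exterior power and an object
with a vanishing symmetric power. When $\operatorname{End}(\one)=\Q$, this property is
preserved by sums, tensor products and retracts \cite{Kim}, \cite[Section 9]{AK}.

\begin{proof}[Proof of Theorem \ref{thm main}(2)]
Let $X\subset\PP^{d+1}_K$ be a smooth hypersurface of degree $\delta$ prime to $p$, with
$d\geq1$. Consider the smooth members of a pencil whose fiber over $0$ is $X$ and whose
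fiber over $\infty$ is the Fermat hypersurface. If $H$ is the hyperplane class, the
relative correspondence $\Delta-\frac1\delta\sum_{a=0}^dH^a\times H^{d-a}$ cuts out the
primitive motive of each fiber. Its cohomology lies in degree $d$ and has some rank $b$.
Let $\kappa$ be the relative correspondence on the $(b+1)$-fold fiber power that cuts out
$\Lambda^{b+1}$ of the primitive motive if $d$ is even, and $\operatorname{Sym}^{b+1}$ if
$d$ is odd.

The motive of a Fermat hypersurface lies in the tensor category generated by curves
\cite{KS}, so it is finite dimensional. A finite dimensional Chow motive without
cohomology is zero \cite{Kim}. Hence $\kappa_\infty=0$, and by Proposition
\ref{prop deform} the tropical class of $\kappa_0$ vanishes. By Theorem
\ref{thm comparison} and duality, this class is the endomorphism of $R(X^{b+1})$ in $\DS$
induced by $\kappa_0$. So $R(X)$ is finite dimensional in $\DS$. We have
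$R(X)\cong\bigoplus_aP_a\otimes S_a$ by Theorem \ref{thm pure}, and each $P_a[a]$ is a
retract of it in $\DS$. Therefore all $P_a$ are finite dimensional.

Now let $\CS$ be the category of finite dimensional Chow motives. We have shown that
$\bar tR(X)=0$ for all such hypersurfaces. By Lemma \ref{lem low}(2) and induction on the
dimension, $\CS=\Chow(k)$.
\end{proof}

\subsection{The Lefschetz standard conjecture}

Here $K=\C_p^\flat$, so that $k\subset K^\circ$. The transformation in (R1) for $O=k$ is an
isomorphism, since this holds for smooth projective varieties.

Let $Y$ be smooth projective over $k$ of dimension $d\ge2$. Choose a pencil of hyperplane
sections with smooth base locus $Z'$ and a smooth member $j\colon Z\to Y$. Let
$\sigma\colon\widetilde Y\to Y$ be the blow-up of $Z'$, and let
$\iota\colon Z\to\widetilde Y$ be the fiber of $\widetilde Y\to\PP^1$ over $0$.

\begin{lem}\label{lem pencil}
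There are algebraic correspondences $\phi$ and $n$ from $Z$ to $Z$, and $\eta$ from $Z$ to
$\widetilde Y$, all preserving cohomological degrees, such that
\[
\iota_*\phi=0,\qquad\phi\iota^*=0,\qquad n\phi=1-\iota^*\eta .
\]
\end{lem}

\begin{proof}
Put $W=\widetilde Y_K$ and rescale the coordinate $s$ on $\PP^1_K$ so that
\eqref{eq constant} holds. Let $X$ be the pullback of $W$ along $s=z+\varpi/z$. This double
cover is branched only inside $\BB$, where $W\to\PP^1$ is smooth. So $X$ is smooth and
projective. The preimage of $\BB$ is the annulus $E=\{|\varpi|\le|z|\le1\}$, and the cover
splits over $\{|s|\ge1\}$. Let $V$ be the part of $W^{\an}$ over $\{|s|\geq1\}$. Then $\Xan$ is
covered by two copies of $V$ and the part over $E$. Taking anti-invariants under
$z\mapsto\varpi/z$ in the Mayer--Vietoris triangle, we get a triangle
\[
h(\UU)\otimes h(W_0)\to h(V)\oplus\bigl(h(E)^-\otimes h(W_0)\bigr)\to h(X)^- .
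\]
We have $h(\UU)\cong h(E)\cong h(\Gm)$. The involution acts by $-1$ on the reduced motive, so
the structure map identifies $h(E)^+$ with $\one$. Cancelling $h(E)^-\otimes h(W_0)$ leaves a
triangle
\[
h(W_0)\to h(V)\to h(X)^-,
\]
whose first map composed with $h(V)\to h(W)$ is $\iota_*$. By \eqref{eq constant} and
$h(\UU)\cong h(\BB\smallsetminus0)$ we also have $h(V)\cong h(W\smallsetminus W_0)$. This is the
fiber of the Gysin map $\iota^*\colon h(W)\to h(W_0)\tw1$. Hence the pair
$C=R(h(X)^-)\in\LS$ has a filtration in degrees $[-1,1]$ with weight complex
\[
h(Z)\xrightarrow{\iota_*}h(\widetilde Y)\xrightarrow{\iota^*}h(Z)\tw1 .
\]
By the proof of Theorem \ref{thm pure}, Lemma \ref{lem split} applies to $C$. The
identities \eqref{eq phi} for $a=1$ are the required ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}(3)]
Let $L$ denote the Lefschetz operator on $\ell$-adic cohomology. By \cite{Kle} it suffices
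to find an algebraic inverse of $L^{d-m}\colon\HH^m(Y)\to\HH^{2d-m}(Y)$ for each $m<d$. The
conjecture holds for curves. By induction on $d$ we may assume that the operator
$\Lambda$ of $Z$ is algebraic; it satisfies $\Lambda^aL^a=1$ on $\HH^m(Z)$ for $a\le d-1-m$.

We first construct algebraic left inverses $\rho_m$ of $j^*\colon\HH^m(Y)\to\HH^m(Z)$ for
$m<d$, by induction on $m$. We have
$\HH^m(\widetilde Y)=\HH^m(Y)\oplus\HH^{m-2}(Z')$, and $\HH^{m-2}(Z')=\HH^{m-2}(Y)$ by weak
Lefschetz. In these terms $\iota^*(y_1,y_2)=j^*(y_1+Ly_2)$. As $j^*$ is injective, it
follows that
\begin{equation}\label{eq blowup}
\iota^*\HH^m(\widetilde Y)=j^*\HH^m(Y),\qquad\sigma_*(\ker\iota^*)\subset L\HH^{m-2}(Y).
\end{equation}
Lemma \ref{lem pencil} gives $\iota^*\eta\iota^*=\iota^*$. So $\sigma^*y-\eta j^*y$ lies in
$\ker\iota^*$ for all $y\in\HH^m(Y)$. With $\theta=\sigma_*\eta$, the map $1-\theta j^*$ thus has
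image in $L\HH^{m-2}(Y)$. On this subspace $\theta'j^*=1$, where
$\theta'=L\rho_{m-2}\Lambda$ (and $\theta'=0$ for $m<2$). Hence
$\rho_m=\theta+\theta'-\theta'j^*\theta$ is a left inverse of $j^*$.

For $m<d-1$ the map $\rho_m$ is the inverse of $j^*$. For $m=d-1$, hard Lefschetz gives
$\HH^{d-1}(Z)=I\oplus I^\perp$ with $I=j^*\HH^{d-1}(Y)$. By \eqref{eq blowup} we have
$I^\perp=\ker\iota_*$. Lemma \ref{lem pencil} shows that $\phi$ has kernel $I$ and image in
$I^\perp$. So $\phi$ is zero on $I$ and invertible on $I^\perp$. Its characteristic polynomial
is rational \cite{KM}. The orthogonal projector onto $I$ is therefore a rational
polynomial in $\phi$, hence algebraic. Composing with it, we arrange that $j^*\rho_{d-1}$ is
this projector.

In all cases the transpose $\rho_m^t$ now satisfies $\rho_m^tj_*=(j^*\rho_m)^t=1$ on
$L^{d-1-m}j^*\HH^m(Y)$. Since $L^{d-m}=j_*L^{d-1-m}j^*$, the algebraic map
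$\rho_m\Lambda^{d-1-m}\rho_m^t$ is the desired inverse.
\end{proof}

\subsection{The converse}

\begin{proof}[Proof of Theorem \ref{thm converse}]
Assume the conjectures of Beilinson and Parshin. Then $\Chow(k)$ is abelian and
semisimple \cite{Ja92}, and there are no maps of non-zero degree between Chow motives in
$\DA(k)$. So every compact motive is a sum of shifted Chow motives, and every non-zero
map from $\one$ to a compact motive is split injective. Write $\TT$ as a filtered colimit of
compact objects under $\one$. We see that $\one\to\TT$ is injective on homotopy sheaves. It is
also surjective on them by Proposition \ref{prop heart}. Hence $\TT\cong\one$.

Let $X$ be smooth and proper over $K$. We may assume that it is defined over a local field.
Write $R(X)^\vee=\bigoplus_rA^r[-r]$ with Chow motives $A^r$. The weight-monodromy conjecture
holds for $X$, by assumption if $K=\C_p$ and by \cite{Del,Ito} if $K=\C_p^\flat$. By
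\eqref{eq graded}, it says that the maps $N^r\colon A^{-r}\to A^r\tw{-r}$ have bijective
$\ell$-adic realizations. The realization is faithful and exact on $\Chow(k)$, so these maps
are isomorphisms. This gives property (L), that is, Liu's conjecture for $X$.

Finally, assume Tate's conjecture. Then Beilinson's conjecture implies Parshin's
\cite{Gei}, and finite dimensionality of all Chow motives implies Beilinson's
\cite{Kah,Ja07}. The two equivalences follow from the first part and Theorem
\ref{thm main}(1) and (2).
\end{proof}

\section{Finiteness}\label{sec finite}

In this section $\Gamma=\Q$ and $k$ has infinite transcendence degree over its prime
field. An example is the completed algebraic closure of $\C(\!(\varpi)\!)$. A motive is
\emph{mixed Tate} if it lies in the thick subcategory generated by the $\one(i)$. We use the
following result of Vial \cite[Section 3]{Via}, which builds on \cite{Ja94}. Over such a
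field $k$, a morphism of Chow motives that is surjective on all Chow groups is split
surjective.

\begin{thm}\label{thm finite}
Let $X$ be a smooth proper variety over $K$. Then all $\HH^{i,j}(\Xan)$ are finite
dimensional if and only if $\Psi h(X)$ is mixed Tate.
\end{thm}

\begin{proof}
For compact $C\in\DA(k)$ put $T^r(C)=\bigoplus_i\Hom(\one\tw i,C\otimes\TT[r])$ and
$T(C)=\bigoplus_rT^r(C)$. By Theorem \ref{thm comparison}, it suffices to show that $T(C)$ is
finite dimensional exactly when $C$ is mixed Tate. One direction follows from
$T(\one)=K^T_*(k)=\Q$.

Let $T(C)$ be finite dimensional. Suppose that $C$ lies in degrees $[a,b]$ for the Chow
weight structure, with weight complex $A^\bullet$. By Corollary \ref{cor chow}, the group
$T^b(C)$ is the cokernel of $\CH_*(A^{b-1})\to\CH_*(A^b)$. So there is a finite sum $P$ of
motives $\one\tw i$ and a map $P\to A^b$ such that $A^{b-1}\oplus P\to A^b$ is surjective on Chow
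groups, and hence split surjective. If $a=b$, then $A^b$ is a retract of $P$ and we are done.
Otherwise the cone $C'$ of $P[-b]\to C$ lies in degrees $[a,b-1]$, and $T(C')$ is finite
dimensional. By induction $C'$ is mixed Tate, and so is $C$.
\end{proof}

\section{Open questions}\label{sec questions}

In Theorem \ref{thm converse} we needed Tate's conjecture to pass from finite
dimensionality to Beilinson's conjecture.

\begin{question}
Does Liu's conjecture imply that homological and numerical equivalence agree over $\Fbar$?
\end{question}

By (R2), the categories of motives over $\C_p$ and $\C_p^\flat$ are equivalent, and by Theorem
\ref{thm comparison} this equivalence preserves tropical cohomology and monodromy. We do
not know that it matches the classes $\LS$ on the two sides. Also, Theorem
\ref{thm converse} does not cover value groups of higher rational rank.

\begin{question}
Does Liu's conjecture over one field with residue field $\Fbar$ imply it over all such
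fields?
\end{question}

We used rational coefficients for Galois descent and for alterations, so we say nothing
about the torsion classes found in \cite{Jell}.

\begin{question}
Does Theorem \ref{thm comparison} have a version with integral coefficients?
\end{question}

\end{document}
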